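\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}
\title{Reflected SPDEs for the Airy Line Ensemble and the Edge Limit of Glauber Dynamics on Lozenge Tilings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract}: We prove that the equilibrium Glauber dynamics on lozenge tilings of a hexagon of size $N$, observed near the arctic curve on the time scale $N^{4/3}$, converges to an infinite system of stochastic heat equations reflected off each other. We show that this system has a unique strong solution, that the Airy line ensemble is reversible for it, and that the ensemble is reached in the long run from deterministic initial data. The main tool is a sup-norm estimate for ordered obstacle problems that does not depend on the number of lines.

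\section{Introduction}

We study the following infinite system of stochastic partial differential equations (SPDEs) with reflection on $\R_+\times\R$:
\begin{equation}\label{spde}
\left\{\begin{array}{l}
\partial_t u_k=\frac12\partial_x^2u_k+\dot W_k+\eta_k-\eta_{k-1},\qquad k\geq1;\\[2pt]
u_1\geq u_2\geq u_3\geq\cdots,\qquad \eta_0=0;\\[2pt]
u_k(0,\cdot)=g_k.
\end{array}\right.
\end{equation}
The $\dot W_k$ are independent space-time white noises with respect to a filtration $(\mathcal F_t)$, and the measure $\eta_k$ is the contact force between lines $k$ and $k+1$. There is no lowest line, so we impose a boundary condition at $k=\infty$. Put
$$\gamma_k(x)=-\frac{x^2+(3\pi k/2)^{2/3}}{\sqrt2},\qquad |f|_T=\sup_{0\le t\leq T,\ x\in\R}\frac{|f(t,x)|}{\cosh x}.$$
The state space $\cS\subset C(\R)^\N$ consists of the sequences $g_1\geq g_2\geq\cdots$ for which $\sup_x|g_k(x)-\gamma_k(x)|/\cosh x$ is finite for all $k$ and tends to $0$ as $k\to\infty$.

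\begin{definition}\label{def}
For a fixed realization of the noise, $(u,\eta)$ is a pathwise solution of \eqref{spde} if

(i) the $u_k$ are continuous on $\R_+\times\R$, $u_k\geq u_{k+1}$, and $u(0)=g$;

(ii) for $k\geq1$, $\eta_k$ is a non-negative Radon measure on $(0,\infty)\times\R$ carried by $\{u_k=u_{k+1}\}$;

(iii) the equations hold in the sense of distributions on $(0,\infty)\times\R$;

(iv) for every $T$, $|u_k-\gamma_k|_T$ is finite and tends to $0$ as $k\to\infty$.

\noindent A solution is an adapted process that is almost surely a pathwise solution.
\end{definition}

A single equation reflected at a wall was solved by Nualart and Pardoux \cite{NP}, and Zambotti \cite{Za} identified its invariant measure as a Brownian bridge conditioned to avoid the wall. By analogy, \eqref{spde} is the formal Langevin equation for infinitely many non-intersecting Brownian lines. The central example of such a family is the parabolic Airy line ensemble
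$$\cL_k(x)=2^{-1/2}\big(\cA_k(x)-x^2\big),\qquad k\geq1,$$
of Pr\"ahofer and Spohn \cite{PS} and Corwin and Hammond \cite{CH}. It describes the steps bordering a crystal facet \cite{FS}, and random lozenge tilings near the arctic curve \cite{P}, \cite{AH1}. Aggarwal and Huang \cite{AH2} characterized it through its Gibbs property. In the infinite-dimensional stochastic differential equations of Osada and Tanemura \cite{OT}, the time is our variable $x$, so they describe one sample of the ensemble and not its evolution in $t$.

These results concern equilibrium. Tilings also have a natural evolution, the single-flip Glauber dynamics, which is the motion of an interface in the three-dimensional Ising model at zero temperature. The time-dependent fluctuations of a facet edge have been discussed in physics by scaling arguments; see \cite{EP}. As far as we know, two questions have remained open. Is the Airy line ensemble the equilibrium of a well-posed Langevin equation? And does the Glauber dynamics have a scaling limit at the arctic curve? We answer both in the affirmative.

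The closest earlier work treats one or two lines. Funaki and Olla \cite{FO} derived the Nualart--Pardoux equation from an interface above a wall. Etheridge and Labb\'e \cite{EL} proved convergence of the stationary corner-flip dynamics for one path above a wall and for two non-crossing paths. For tilings there are mixing time bounds, for the Glauber dynamics or for variants that flip whole towers of cubes (for example \cite{LRS}, \cite{Wi}, \cite{CMT}), and a hydrodynamic limit for one such variant \cite{LT}. A dynamics for the related bead model is studied in \cite{CGT}.

The new difficulty is that no finite group of lines is autonomous. Line $k$ lies at distance about $k^{-1/3}$ from its neighbours and meets them after a time about $k^{-4/3}$. These times are summable, so an influence from $k=\infty$ cannot be excluded by counting collisions. We resolve this with an idea of Zhang \cite{Zh}. To treat lattice approximations of one reflected SPDE, Zhang bounded the solution of a Skorohod-type system by its time-dependent boundary, in the supremum norm and uniformly in the dimension, by differentiating a sum of powers of positive parts. We run that argument with the number of lines as the dimension and with line $m+1$ as the boundary. It then suffices to know that deep lines are almost deterministic, uniformly in time. The use of rigid deep lines as a boundary condition has a static precedent in \cite{AH1}, \cite{AH2}.

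The paper is arranged as follows. Section 2 defines the lattice dynamics and states the results. Section 3 contains the deterministic estimates. In Section 4 we prove tightness of the lattice dynamics and show that its limit points satisfy the equations. In Section 5 we verify the condition at $k=\infty$ and deduce well-posedness and convergence. Section 6 treats the long time behaviour.

\begin{remark}
The system \eqref{spde} is solved for all initial data in $\cS$, but the lattice dynamics is started in equilibrium. We make no claim about the dynamics in the bulk of the tiling.
\end{remark}

\section{The lattice dynamics and the main results}

For each $N$ fix integers $M_N\geq1$ and $y_N^-<0<y_N^+$. Let $\Omega_N\neq\emptyset$ be the set of integer arrays $h=(h_k(y))$, $1\leq k\leq M_N$, $y_N^-\leq y\leq y_N^+$, with arbitrary prescribed values at $y=y_N^\pm$, such that
$$h_k(y+1)-h_k(y)\in\{0,1\},\qquad h_k(y)\geq h_{k+1}(y).$$
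The paths $h_k-k$ are the usual non-intersecting paths that encode a lozenge tiling. Write $h'\sim h$ if $h,h'\in\Omega_N$ differ in exactly one coordinate. This move, called a flip, rotates three lozenges. The Glauber dynamics $h(\tau)$ is the Markov chain with generator
$$\cG f(h)=\tfrac12\sum_{h'\sim h}\big(f(h')-f(h)\big).$$
We start it from the uniform measure $\pi$ on $\Omega_N$, which is reversible.

Given real numbers $\ell=\ell_N>0$, $b_N$, $\theta_N$ and $\theta\in(0,1)$, put $\sigma^2=\theta(1-\theta)$ and
$$u^N_k(t,x)=\frac{h_k(\ell^2t,\ell x)-b_N-\theta_N\ell x}{\sigma\sqrt\ell},$$
with linear interpolation in $x$. Outside the range of definition, extend $u^N$ in any way that is continuous in $x$. We assume:

\medskip
\noindent{\bf (H.1)}. $\ell\to\infty$, $M_N\to\infty$, $|y_N^\pm|/\ell\to\infty$ and $\theta_N\to\theta$.

\noindent{\bf (H.2)}. $u^N(0)$ converges in law to $\cL$ in $C(\R)^\N$, with the topology of locally uniform convergence.

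\begin{theorem}\label{wp}
For every $\mathcal F_0$-measurable $g$ with values in $\cS$, the system \eqref{spde} has a unique solution. It is a measurable function of $(g,W)$ and defines a Markov process on $\cS$. The law of $\cL$ is carried by $\cS$ and is reversible for this process.
\end{theorem}

\begin{theorem}\label{conv}
Under (H.1) and (H.2), $u^N$ converges in law in $D(\R_+,C(\R)^\N)$ to the solution of \eqref{spde} with initial law $\cL$.
\end{theorem}

\begin{theorem}\label{long}
Let $u$ and $v$ solve \eqref{spde} with the same noise, where $u(0)$ has the law of $\cL$ and $v(0)=\gamma$. Then for every $x$,
$$\lim_{t\to\infty}\sum_{k\geq1}E|v_k(t,x)-u_k(t,x)|^8=0.$$
Consequently $v(t)$ converges to $\cL$ in finite-dimensional distributions, and $(u(0),u(t))$ converges in law to two independent copies of $\cL$.
\end{theorem}

Tilings of the hexagon with sides $m_1N,m_2N,m_3N$ correspond to $m_1N$ paths of $(m_2+m_3)N$ steps from height $0$ to height $m_3N$. The top path has a concave limit shape $f$, whose curved part is an arc of the arctic ellipse. Take $x_0$ in the interior of this arc, move the origin to the column $\lfloor Nx_0\rfloor$, and set
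\begin{equation}\label{hex}
\theta_N=\theta=f'(x_0),\qquad b_N=Nf(x_0),\qquad \ell=\big(2\sigma^2N^2/f''(x_0)^2\big)^{1/3}.
\end{equation}
Then (H.1) is clear, and (H.2) is the main theorem of \cite{AH1} applied to the hexagon (see also \cite{P}). The other five arcs are obtained by lattice symmetries, which preserve the dynamics.

\begin{corollary}
Near any point of the arctic ellipse other than the six tangency points, the equilibrium Glauber dynamics of the hexagon converges to the stationary solution of \eqref{spde} under the scaling \eqref{hex}. Height, space and time scale as $N^{1/3}$, $N^{2/3}$ and $N^{4/3}$.
\end{corollary}

We close the section with the known properties of $\cA$ that we use. Here $\|\cdot\|_p$ is the $L^p$ norm of a random variable, $1\le p<\infty$, and $C_p$ does not depend on $k$.

\medskip
\noindent{\bf (A.1)}. The lines $\cA_k$ are continuous and strictly ordered \cite{CH}. The ensemble is stationary and ergodic under shifts in $x$ \cite{CS}.

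\noindent{\bf (A.2)}. $\|\cA_k(0)+(3\pi k/2)^{2/3}\|_p\leq C_pk^{-1/4}$.

\noindent{\bf (A.3)}. $\|\cA_k(x)-\cA_k(y)\|_p\leq C_p|x-y|^{1/2}$.
\medskip

Property (A.2) is a weak form of rigidity; see \cite{DV}. Indeed, for $s\geq0$ the number of $k$ with $\cA_k(0)>-s$ is a sum of independent Bernoulli variables, with mean $\frac2{3\pi}s^{3/2}+O(1)$ and variance $O(\log(2+s))$ \cite{So}. Bernstein's inequality and the upper tail of $\cA_1(0)$ give (A.2).

For (A.3), compare \cite{DV} and \cite{Wu}. It can be seen directly from the fact that $\cA$ is the edge limit of the stationary Dyson Brownian motion. That process is reversible, and the martingale part of each rescaled eigenvalue is a Brownian motion of rate $2$. By the identity \eqref{lz} below, each increment is the average of two $N(0,2|x-y|)$ variables. Fatou's lemma gives (A.3).

\section{Deterministic ordered systems}

Write $H=\partial_t-\frac12\partial_x^2$. Let $G_t$ be its heat kernel on $\R$ and $P_t$ its semigroup. The functions
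$$\psi_1=e^{t/2}\cosh x,\qquad \psi_2=e^{2t}\cosh 2x$$
satisfy $H\psi_1=H\psi_2=0$.

\begin{definition}
Let $\xi_1,\dots,\xi_m$ be distributions on an open set $O\subset\R^2$. An ordered system of length $m$ driven by $\xi$ consists of continuous functions $u_1\geq\dots\geq u_{m+1}$ and non-negative Radon measures $\eta_0,\dots,\eta_m$ on $O$ such that, for $1\leq k\leq m$,
$$Hu_k=\xi_k+\eta_k-\eta_{k-1},\qquad \eta_k(\{u_k>u_{k+1}\})=0.$$
It is called free if $\eta_0=0$.
\end{definition}

No equation is imposed on $u_{m+1}$, which acts as a moving floor. Any $m+1$ consecutive lines of a pathwise solution form an ordered system, and the first $m+1$ lines form a free one.

\begin{lemma}\label{kato}
Let $(u,\eta)$ and $(v,\zeta)$ be ordered systems of length $m$ driven by the same $\xi$, the second one free. Let $H\psi=0$, $p\geq4$ and $z_k=(u_k-v_k-\psi)^+$. If $z_{m+1}=0$ on $O$, then $\partial_x(z_k^{p/2})\in L^2_{loc}(O)$ and
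$$H\Big(\sum_{k=1}^mz_k^p\Big)+\sum_{k=1}^m\big|\partial_x(z_k^{p/2})\big|^2\leq0\quad\mbox{in the sense of distributions.}$$
\end{lemma}

\noindent{\bf Proof}. Put $\mu_k=\eta_k-\zeta_k$. Let $\rho_\delta$ be a space-time mollifier and $z_{k,\delta}=((u_k-v_k-\psi)*\rho_\delta)^+$. Since $2(p-1)/p\geq1$, the chain rule gives
$$H(z_{k,\delta}^p)+\big|\partial_x(z_{k,\delta}^{p/2})\big|^2\leq p\,z_{k,\delta}^{p-1}\,\big((\mu_k-\mu_{k-1})*\rho_\delta\big).$$
As $z_{k,\delta}\to z_k$ locally uniformly, the right side converges in distributions to $pz_k^{p-1}(\mu_k-\mu_{k-1})$. Hence the gradients are bounded in $L^2_{loc}$, and the inequality passes to the limit by weak lower semicontinuity. Because $z_{m+1}=0$ and $\zeta_0=0$,
$$\sum_{k=1}^mz_k^{p-1}(\mu_k-\mu_{k-1})=\sum_{k=1}^m\big(z_k^{p-1}-z_{k+1}^{p-1}\big)(\eta_k-\zeta_k)-z_1^{p-1}\eta_0.$$
Where $u_k=u_{k+1}$, the ordering of $v$ gives $z_k\leq z_{k+1}$. Where $v_k=v_{k+1}$, the ordering of $u$ gives $z_k\geq z_{k+1}$. So every term is non-positive. $\square$

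\medskip
The next estimate is our counterpart of \cite[Lemma 3.2]{Zh}.

\begin{lemma}\label{comp}
Let $u,v,\psi$ be continuous on $Q=[0,T]\times[-L,L]$. In the interior of $Q$, suppose that $H\psi=0$ and that $u,v$ are ordered systems of length $m$ driven by the same $\xi$, with $v$ free. Assume that $u_k\leq v_k+\psi$ holds on the parabolic boundary for $k\leq m$, and on all of $Q$ for $k=m+1$. Then it holds on $Q$ for every $k$.
\end{lemma}

\noindent{\bf Proof}. By Lemma \ref{kato}, $\sum_kz_k^4$ is a continuous subsolution of the heat equation. It vanishes on the parabolic boundary, and therefore on $Q$. $\square$

\begin{lemma}\label{energy}
Let $u,v$ be pathwise solutions of \eqref{spde} with the same noise, and $w=v-u$. For $p\geq4$ and $0\leq s<t$, whenever the right side is finite,
\begin{multline}\label{en}
\sum_k|w_k(t,x)|^p+\sum_k\int_s^t\!\!\int_\R G_{t-r}(x-y)\big|\partial_y|w_k|^{p/2}\big|^2(r,y)\,dy\,dr\\
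\leq P_{t-s}\Big(\sum_k|w_k(s,\cdot)|^p\Big)(x).
\end{multline}
In particular, pathwise solutions are determined by their initial data.
\end{lemma}

\noindent{\bf Proof}. Fix $\varepsilon>0$ and put $Z_k=(|w_k|-\varepsilon\psi_1)^+$. By (iv), on $[0,t]\times\R$ each $Z_k$ is $O(\cosh x)$, and $Z_k=0$ for all $k$ beyond some $m$. Apply Lemma \ref{kato} with $\psi=\varepsilon\psi_1$ to $(u,v)$ and to $(v,u)$. The two positive parts have disjoint supports, so
$$H\Big(\sum_kZ_k^p\Big)+\sum_k|\partial_x(Z_k^{p/2})|^2\leq0.$$
Test this against $G_{t+\delta-r}(x-y)$ on $[s,t]\times\R$, which the exponential growth bound permits, and let $\delta\to0$. This gives \eqref{en} with $Z_k$ in place of $|w_k|$. Now let $\varepsilon\to0$, using monotone convergence and weak lower semicontinuity. Finally, $u$ determines $\eta$ through the equations. $\square$

\medskip
We also need existence for finitely many lines. We use the following result of \cite{NP}, quoted as Proposition 4.1 in \cite{Zh}. Let $F\in C(Q)$ vanish at $x=\pm L$ and satisfy $F(0,\cdot)\leq0$. There is a unique $Y=\Gamma(F)\in C(Q)$, vanishing on the parabolic boundary, such that $Y\geq F$ and $HY$ is a non-negative measure carried by $\{Y=F\}$. Moreover $\sup_Q|\Gamma(F)-\Gamma(F')|\leq\sup_Q|F-F'|$.

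\begin{proposition}\label{finite}
Let $V_1,\dots,V_{m+1}\in C(Q)$ vanish at $x=\pm L$, with $V_1\geq\dots\geq V_{m+1}$ at $t=0$. There is a free ordered system $u$, continuous on $Q$ and driven by $(HV_k)_{k\leq m}$, such that $u_{m+1}=V_{m+1}$ on $Q$ and $u_k=V_k$ on the parabolic boundary. Its restriction to $[0,t]$ is a continuous function of the restriction of $V$ to $[0,t]$.
\end{proposition}

\noindent{\bf Proof}. We use a fixed point argument in the manner of \cite{HR}. With $Y_0=0$, consider the equations
\begin{align*}
Y_k&=\Gamma\big(\tfrac12(Y_{k-1}+Y_{k+1}+V_{k+1}-V_k)\big),\qquad 1\leq k<m,\\
Y_m&=\Gamma(Y_{m-1}+V_{m+1}-V_m),
\end{align*}
for continuous $Y_k$ vanishing on the parabolic boundary. In the norm $\max_k\sup_Q|Y_k|/\sin\frac{k\pi}{2m}$, the right side is a contraction with constant $\cos\frac\pi{2m}$. Its fixed point is Lipschitz in $V$ on every time interval $[0,t]$. Set $u_k=V_k+Y_k-Y_{k-1}$ and $\eta_k=HY_k$ for $k\le m$. Then $u_k-u_{k+1}$ is a positive multiple of the difference between $Y_k$ and its obstacle. This gives the ordering and the condition on $\eta_k$. $\square$

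\section{Limit points of the lattice dynamics}

In this section we assume (H.1) and (H.2), fix $k$, and take $N$ large. Put
$$s_k=h_1+\dots+h_k,\qquad \Delta f(y)=f(y+1)-2f(y)+f(y-1).$$
Let $E^y$ be the conditional expectation under $\pi$ given all columns other than $y$. The Dirichlet form is $\cE=\sum_y\cE_y$, where $\cE_y(f)=\frac14E\sum(f(h')-f(h))^2$ and the inner sum is over the flips in column $y$. Let $B_k(y)$ be the event that $h_i(y-1)=h_{i+1}(y-1)$ for some $i\leq k$. By (H.2) and (A.1), for every $L$,
\begin{equation}\label{rare}
\max_{|y|\leq L\ell}\pi(B_k(y))\to0.
\end{equation}

On the lattice, the forces that two touching paths exert on each other are not opposite. The next lemma separates a true contact force from a remainder. Define $F_k$ and $R_k$ by
\begin{equation}\label{dec}
F_k(y)=-E^y[\Delta s_k(y)],\qquad 2\cG s_k(y)=\Delta s_k(y)+F_k(y)+R_k(y).
\end{equation}

\begin{lemma}\label{tower}
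(a) $F_k(y)\geq0$, and $F_k(y)>0$ implies $h_k(y)-h_{k+1}(y)\leq1$.

(b) $|E[R_k(y)f]|\leq C_k\,\pi(B_k(y))^{1/2}\cE_y(f)^{1/2}$ for all $f:\Omega_N\to\R$.

(c) Outside $B_k(y)$, the coordinate $h_k(y)$ can flip if and only if $|\Delta h_k(y)|=1$.
\end{lemma}

\noindent{\bf Proof}. Fix the columns other than $y$, and put $n_i=h_i(y-1)+h_i(y+1)$. The constraint on increments says that $h_i(y)\in\{\lfloor n_i/2\rfloor,\lceil n_i/2\rceil\}$. The constraint $h_i(y)\geq h_{i+1}(y)$ is then automatic unless $n_i=n_{i+1}$ is odd.

As in \cite{LRS}, call a maximal set of indices with the same odd value of $n_i$ a tower. Its paths agree at $y-1$ and at $y+1$. In a tower of $m$ paths, the first $r$ take the upper value and the others the lower one. Under $E^y$, the variables $r$ of different towers are independent and uniform on $\{0,\dots,m\}$. A flip changes one of them by $\pm1$. Outside $B_k(y)$, all towers meeting $\{1,\dots,k\}$ have $m=1$, which proves (c).

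Paths in no tower contribute nothing to \eqref{dec}. A tower having $j\geq1$ indices in $\{1,\dots,k\}$ contributes $j-2\min(r,j)$ to $\Delta s_k(y)$, and $1_{r=0}-1_{r=j}$ to $2\cG s_k(y)$. Its contribution to $F_k(y)$ is therefore $j(m-j)/(m+1)$. This vanishes unless the tower contains $k$ and $k+1$, and (a) follows.

The contribution of the tower to $R_k(y)$ is
$$q(r)=1_{r=0}-1_{r=j}-j+2\min(r,j)-\frac{j(m-j)}{m+1}.$$
We have $\sum_rq(r)=0$, and $q\equiv0$ if $m=1$. For $r>j$, $q(r)=j(j+1)/(m+1)$. Hence $\sum_r|q(r)|\leq C_k$, uniformly in $m$. Regarding $f$ as a function of $r$, summation by parts gives
$$\Big|\sum_{r=0}^mq(r)f(r)\Big|\leq C_k1_{m\geq2}\sum_{r=0}^{m-1}|f(r+1)-f(r)|.$$
Divide by $m+1$ and sum over the at most $k$ towers involved. Taking expectations and using the Cauchy--Schwarz inequality yields (b). $\square$

\medskip
As in \cite{EL}, time increments are controlled by the decomposition of Lyons and Zheng \cite{LZ}.

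\begin{lemma}\label{time}
Let $f(h)=\sum_y\alpha(y)h_i(y)$ and $p\geq2$. With $C_p$ independent of $i$ and $N$,
$$\Big\|\sup_{s\leq\tau}|f(h(s))-f(h(0))|\Big\|_p\leq C_p\big(\sqrt\tau\,|\alpha|_{2}+|\alpha|_\infty\big).$$
\end{lemma}

\noindent{\bf Proof}. Let $M$ and $\hat M$ be the Dynkin martingales of $f$ for the chain and for its time reversal on $[0,\tau]$, which has the same law. The drift terms cancel in
\begin{equation}\label{lz}
2\big(f(h(s))-f(h(0))\big)=M_s-(\hat M_\tau-\hat M_{\tau-s}),
\end{equation}
which holds outside the jump times. Both martingales have predictable bracket at most $\tau|\alpha|_2^2$ and jumps at most $|\alpha|_\infty$. Apply the Burkholder--Rosenthal inequality. $\square$

\begin{proposition}\label{tight}
The sequence $u^N$ is tight, and its limit points are continuous.
\end{proposition}

\noindent{\bf Proof}. It suffices to treat $S^N_k=u_1^N+\dots+u_k^N$ on $[0,T]\times[-L,L]$. For $n\leq\ell$ a power of $2$ and $y\in n\Z$, put
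$$A_n(y)=\frac1n\sum_{z=y}^{y+n-1}\big(s_k(z)-kb_N-k\theta_Nz\big),\qquad d_n(y)=\frac{A_n(y)-A_n(y-n)}n.$$

{\bf Step 1}. We bound $X=X_n(y)=n(d_n(y+n)-d_n(y))$ from above. We can write
$$X=\sum_z\alpha(z)s_k(z)=\sum_z\phi(z)\Delta s_k(z),\qquad \phi(z)=\frac1n\sum_{z'=y}^{y+n-1}(n-|z-z'|)^+.$$
Here $|\alpha|\leq2/n$, $\alpha$ is supported on $3n$ sites, $\phi\geq0$ and $\sum\phi=n^2$. Let $X^z$ be the minimum of $X$ over the admissible values of column $z$, the other columns being fixed. Then $0\leq X-X^z\leq2k^{}/n$. Let $p\geq3$. Lemma \ref{tower}(a) gives $E[\Delta s_k(z)(X^z)_+^{p-1}]\leq0$. Since $|\Delta s_k|\leq k$,
$$EX_+^p=\sum_z\phi(z)E\big[\Delta s_k(z)X_+^{p-1}\big]\leq2(p-1)k^2n\,EX_+^{p-2}.$$
Thus $\|X_+\|_p\leq C\sqrt n$. By Lemma \ref{time}, the same bound holds for the supremum of $X_+$ over any time interval of length $n^2$.

The range $\tau\leq T\ell^2$, $y\in n\Z$, $|y|\leq(L+10)\ell$ is covered by $O((\ell/n)^3)$ pairs of such an interval and a site. With $p=24$, the supremum of $X_+$ over this range has $L^p$ norm at most $C\sqrt\ell(n/\ell)^{3/8}$. Summing over $n$, we find $\Lambda_N$ with $\sup_NE\Lambda_N<\infty$ such that, throughout the range and for all $n$,
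\begin{equation}\label{oneside}
d_n(y+n)\leq d_n(y)+e_n,\qquad e_n=\Lambda_N\ell^{1/4}n^{-3/4}.
\end{equation}

{\bf Step 2}. We deduce a two-sided bound. For $y'\in2n\Z$,
$$d_{2n}(y')=\tfrac14d_n(y'-n)+\tfrac12d_n(y')+\tfrac14d_n(y'+n).$$
Given $y\in n\Z$, choose $y',y''\in2n\Z$ with $y-y'$ and $y''-y$ in $\{n,2n\}$. By \eqref{oneside},
\begin{equation}\label{refine}
d_{2n}(y'')-3e_n\leq d_n(y)\leq d_{2n}(y')+3e_n.
\end{equation}
At the largest scale $n_0\in(\ell/2,\ell]$ only boundedly many averages occur. By (H.2) and Lemma \ref{time}, they are bounded in absolute value up to time $T\ell^2$ by $\Lambda_N'\sqrt\ell$, with $\Lambda_N'$ tight. Iterating \eqref{refine} up to this scale gives
$$|A_n(y)-A_n(y-n)|\leq C(\Lambda_N+\Lambda_N')\sqrt\ell\,(n/\ell)^{1/4},\qquad |y|\leq(L+2)\ell.$$
Each block average is the mean of the averages over its two halves. Summing over scales, we conclude that $\sup_{t\leq T}\|S_k^N(t)\|_{C^{1/4}[-L,L]}$ is tight.

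{\bf Step 3}. Fix $\delta>0$ and take $n\in(\delta\ell/2,\delta\ell]$. By Step 2, $S^N_k$ differs from the block averages $A_n/(\sigma\sqrt\ell)$ by at most a tight multiple of $\delta^{1/4}$. By Lemma \ref{time}, the oscillation of such an average over a macroscopic time $\varepsilon$ has fourth moment at most $C(\varepsilon/\delta)^2+o(1)$. A union bound over $O(1/(\varepsilon\delta))$ cells shows that the largest oscillation tends to $0$ in probability as $N\to\infty$ and then $\varepsilon\to0$. This proves asymptotic equicontinuity. $\square$

\begin{lemma}\label{corner}
Let $I_k(y)$ be the indicator that $h_k(y)$ can flip. For $\varphi\in C_c(\R)$,
$$\frac1\ell\sum_y\varphi(y/\ell)I_k(y)\to2\sigma^2\int\varphi\,dx\quad\mbox{in }L^1(\pi).$$
\end{lemma}

\noindent{\bf Proof}. By \eqref{rare} and Lemma \ref{tower}(c), we may replace $I_k$ by $|\Delta h_k|$. Use blocks $[y,y+n]$ with $n=\lfloor\delta\sqrt\ell\rfloor$. Suppose that $h_k(y)$ is at distance at least $n$ from the neighbouring paths. By (H.2) and (A.1), this has probability tending to $1$, uniformly over the relevant blocks, as $N\to\infty$ and then $\delta\to0$.

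On this event, condition on all coordinates except those of $h_k$ strictly inside the block. The $n$ increments of $h_k$ then form a uniform arrangement of zeros and ones with a given mean $\hat\theta$. The number of unequal adjacent pairs has mean $2\hat\theta(1-\hat\theta)n$ and variance $O(n)$. Finally,
$$\hat\theta-\theta_N=\frac{\sigma\sqrt\ell}{n}\Big(u^N_k\big(0,\tfrac{y+n}\ell\big)-u^N_k\big(0,\tfrac y\ell\big)\Big).$$
By (H.2) this tends to $0$ in probability for fixed $\delta$, uniformly over the blocks. Summing over the blocks proves the lemma. $\square$

\begin{proposition}\label{ident}
Every limit point $u$ of $u^N$ can be realized together with measures $\eta_k$ and independent white noises $\dot W_k$, the noises being independent of $u(0)$, so that (i)--(iii) of Definition \ref{def} hold almost surely. The process $u$ is stationary and reversible, with marginal $\cL$. For $\varphi\in C_c^\infty(\R)$ and $p\geq2$,
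\begin{equation}\label{limtime}
\|(u_k(t)-u_k(s),\varphi)\|_p\leq C_p|t-s|^{1/2}\|\varphi\|_{L^2(\R)},
\end{equation}
where $C_p$ does not depend on $k$.
\end{proposition}

\noindent{\bf Proof}. Stationarity, reversibility and the ordering pass to the limit. Lemma \ref{time} and Fatou's lemma give \eqref{limtime}.

Write $(f,\varphi)_N=\ell^{-1}\sum_yf(y/\ell)\varphi(y/\ell)$, and let $\Delta_N$ be the discrete Laplacian of mesh $1/\ell$. Let $M_i^N(t,\varphi)$ be the Dynkin martingale of $(u_i^N(t),\varphi)_N$, and put
$$\eta_k^N(ds,dx)=\frac{\sqrt\ell}{2\sigma}\sum_yF_k(y)(h(\ell^2s))\,\delta_{y/\ell}(dx)\,ds.$$
By \eqref{dec},
\begin{multline}\label{disc}
(S_k^N(t)-S_k^N(0),\varphi)_N=\frac12\int_0^t(S_k^N(s),\Delta_N\varphi)_N\,ds+\sum_{i\leq k}M_i^N(t,\varphi)\\
+\int_0^t\!\!\int\varphi\,d\eta_k^N+\int_0^{\ell^2t}\Xi(h(s))\,ds,
\end{multline}
where $\Xi=(2\sigma\ell^{3/2})^{-1}\sum_y\varphi(y/\ell)R_k(y)$. Lemma \ref{tower}(b) and \eqref{rare} give $|E[\Xi f]|^2\leq\kappa_N\cE(f)$ for all $f$, with $\kappa_N=o(\ell^{-2})$. By the spectral theorem, as in \cite{KV}, the last term of \eqref{disc} has second moment at most $2\kappa_N\ell^2t$. This tends to $0$.

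The martingales have jumps $O(\ell^{-3/2})$ and are orthogonal for different $i$. Also
$$\langle M_i^N(\varphi),M_i^N(\tilde\varphi)\rangle_t=\frac1{2\sigma^2\ell}\int_0^t\sum_y(\varphi\tilde\varphi)(y/\ell)\,I_i(y)(h(\ell^2s))\,ds.$$
This is bounded, and it converges to $t\int\varphi\tilde\varphi$ by Lemma \ref{corner} and stationarity. Let $\varphi$ range over a countable dense set. By the martingale central limit theorem, the limits are Brownian motions with these covariances, in a filtration that contains $u(0)$. They define the white noises.

Taking $\varphi\geq0$ in \eqref{disc} shows that the non-negative measures $\eta_k^N$ are tight in the vague topology. Pass to a joint subsequential limit. Integrating \eqref{disc} against test functions of $t$ gives
$$H(u_1+\dots+u_k)=\dot W_1+\dots+\dot W_k+\eta_k\quad\mbox{for all }k,$$
which is (iii). By Lemma \ref{tower}(a), $u_k^N-u^N_{k+1}\leq(\sigma\sqrt\ell)^{-1}$ holds $\eta_k^N$-almost everywhere. Since the lines converge locally uniformly, (ii) follows. $\square$

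\section{Well-posedness and convergence of the dynamics}

We first show that the rigidity of the deep lines holds uniformly in time. Fix $T$ and put
$$r_K(u)=\sup_{k>K}|u_k-\gamma_k|_T,\qquad K\geq0.$$

\begin{proposition}\label{rigid}
Every limit point $u$ in Proposition \ref{ident} satisfies $E\,r_K(u)^{32}\leq C_T(1+K)^{-3}$. In particular, it is almost surely a pathwise solution.
\end{proposition}

\noindent{\bf Proof}. Put $U_k=u_k-\gamma_k$. By (A.2) and (A.3),
$$\|U_k(t,x)\|_p\leq C_pk^{-1/4},\qquad \|U_k(t,x)-U_k(t,y)\|_p\leq C_p|x-y|^{1/2}.$$
Use \eqref{limtime} with a mollifier of width $\delta$ centred at $x$. This gives
$$\|U_k(t,x)-U_k(s,x)\|_p\leq C_p\big(\delta^{1/2}+|t-s|^{1/2}\delta^{-1/2}\big),$$
and we choose $\delta=|t-s|^{1/2}$. Taking the geometric mean with the first bound, we obtain on each rectangle $[0,T]\times[j,j+1]$
$$\|U_k(t,x)-U_k(s,y)\|_p\leq C_{p,T}\,k^{-1/8}(|t-s|+|x-y|)^{1/8}.$$
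Kolmogorov's criterion with $p=32$ shows that the supremum of $|U_k|^{32}$ over the rectangle has mean at most $C_Tk^{-4}$, uniformly in $j$. Sum over $j\in\Z$ with the weight $(\cosh j)^{-32}$, and then over $k>K$. $\square$

\medskip
\noindent{\bf Proof of Theorems \ref{wp} and \ref{conv}}. Uniqueness is part of Lemma \ref{energy}. For existence we approximate by finite systems, and use stationary solutions with shifted labels as barriers.

{\bf Step 1}. Let $\chi_m:\R\to[0,1]$ be continuous, equal to $1$ on $[-m,m]$ and to $0$ at $\pm(m+1)$. For $k\leq m$, let $V_k$ solve $HV_k=\dot W_k$ on $[-m-1,m+1]$, with zero boundary values and initial value $\chi_mg_k$. Put $V_{m+1}=\chi_mg_{m+1}$. Let $u^m$ be the adapted system given by Proposition \ref{finite}.

For $k\leq m+1$ and $|x|\geq m$ we have $|g_k(x)|\leq C\cosh x$, where $C$ depends only on $g$. After enlarging $C$,
\begin{equation}\label{cut}
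|\chi_mg_k-g_k|\leq Ce^{-m}\psi_2,\qquad k\leq m+1.
\end{equation}

{\bf Step 2}. The hexagon satisfies (H.1) and (H.2), so it provides a limit point as in Propositions \ref{ident} and \ref{rigid}. Extend the probability space by independent noises $W_k$, $k\leq0$. By sampling from regular conditional laws, construct for each $j\in\Z$ a process $a^j$ such that $(a^j,(W_{k+j})_{k\geq1})$ has the law of that limit point and its noise. These processes are used only pathwise, so they need not be adapted. By Proposition \ref{rigid} and the Borel--Cantelli lemma,
$$\varepsilon_K:=r_K(g)+r_K(a^K)+r_K(a^{-K})\to0\quad\mbox{almost surely}.$$
For all $k\geq1$ and $t\leq T$, the ordering gives
\begin{align*}
g_{k+K}&\leq a^K_{k+K}+\varepsilon_K\psi_1\leq a^K_k+\varepsilon_K\psi_1,\\
a^{-K}_{k+K}&\leq g_{k+K}+\varepsilon_K\psi_1\leq g_k+\varepsilon_K\psi_1.
\end{align*}
Apply Lemma \ref{comp} first to $(u^m_{k+K})_k$ and the free system $(a^K_k)_k$, and then to $(a^{-K}_{k+K})_k$ and the free system $(u_k^m)_k$. In each case the driving noises agree. The inequalities above and \eqref{cut} give the hypotheses on the parabolic boundary and on the floor. We obtain, for $K<k\leq m$,
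\begin{equation}\label{barrier}
a^{-K}_{k+K}-\psi\leq u_k^m\leq a^K_{k-K}+\psi,\qquad \psi=\varepsilon_K\psi_1+Ce^{-m}\psi_2.
\end{equation}

{\bf Step 3}. Given $\varepsilon>0$, choose $K$ with $\varepsilon_K<\varepsilon/2$. As $k\to\infty$, both $|a_k^{\pm K}-\gamma_k|_T$ and the constants $\gamma_{k\pm K}-\gamma_k$ tend to $0$. So there is $k_0$, independent of $m$, such that
\begin{equation}\label{deep}
|u^m_k-\gamma_k|\leq\varepsilon\psi_1+Ce^{-m}\psi_2,\qquad k_0\leq k\leq m.
\end{equation}
Let $m'\geq m\geq k_0$, and compare $u^m$ with $u^{m'}$ on $[0,T]\times[-m,m]$. Their initial values agree. At $|x|=m$ they differ by at most $C'e^{-m}\psi_2$, by \eqref{barrier} with $K=0$; we take $C'\geq2C$. Line $k_0$ and the later lines are controlled by \eqref{deep}. Lemma \ref{comp} carries this bound to the earlier lines without loss:
$$|u_k^m-u_k^{m'}|\leq2\varepsilon\psi_1+C'e^{-m}\psi_2,\qquad 1\leq k\leq m.$$
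As $\varepsilon$ and $T$ are arbitrary, each $u_k^m$ converges locally uniformly, almost surely. The limit $u$ is adapted and is a measurable function of $(g,W)$.

The measures $\eta_k^m=\sum_{i\leq k}(Hu_i^m-\dot W_i)$ are non-negative and converge as distributions, hence vaguely. This gives (i)--(iii). Condition (iv) follows from \eqref{deep} and from \eqref{barrier} with $K=0$. Thus $u$ is a solution. By uniqueness, $u(s+\cdot)$ is the solution started from $u(s)$ and driven by the noise after time $s$, which gives the Markov property.

{\bf Step 4}. Assume (H.1) and (H.2). By Propositions \ref{ident} and \ref{rigid}, every limit point of $u^N$ is a pathwise solution whose initial value has law $\cL$ and is independent of the noise. In particular $\cL\in\cS$ almost surely. By Lemma \ref{energy}, the limit point coincides with the solution constructed above, so its law is determined. Together with Proposition \ref{tight}, this proves Theorem \ref{conv}. The limit points are stationary and reversible, and the case of the hexagon therefore completes the proof of Theorem \ref{wp}. $\square$

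\section{The long time behaviour}

\begin{lemma}\label{contact}
For the solution with initial law $\cL$, almost surely $\eta_k((0,t)\times\R)>0$ for all $k\geq1$ and $t>0$.
\end{lemma}

\noindent{\bf Proof}. It is enough to fix $k$ and $t$. Put $Y=\sum_{i\leq k}(u_i-\gamma_i)$. On the event $\eta_k((0,t)\times\R)=0$ we have $HY=-k/\sqrt2+\sum_{i\leq k}\dot W_i$ up to time $t$. Since $Y$ grows at most exponentially in $x$, on this event
$$Y(t)=P_tY(0)-kt/\sqrt2+\sum_{i\leq k}\int_0^tP_{t-s}\,dW_i(s).$$
Average over $x\in[0,R]$ and let $R\to\infty$. By (A.1), the averages of $Y(t)$ and of $P_tY(0)$ converge in $L^2$ to the same constant. The average of the stochastic convolution tends to $0$ in $L^2$. Hence the event has probability zero. $\square$

\medskip
\noindent{\bf Proof of Theorem \ref{long}}. Put $w=v-u$ and $e(t)=\sum_kE|w_k(t,0)|^8$.

{\bf Step 1}. The function $\gamma_k(\cdot+z)-\gamma_k$ is affine and does not depend on $k$. Hence translating $u-\gamma$ and the noise in $x$ maps solutions to solutions. By uniqueness, $(u-\gamma,v-\gamma)$ is stationary in $x$. By (A.2), $e(0)<\infty$. Taking expectations in \eqref{en} shows that $e$ decreases to a limit $e(\infty)$, and that
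\begin{equation}\label{diss}
\int_0^\infty\sum_kE\int_0^1\big|\partial_x|w_k|^4\big|^2\,dx\,dt\leq e(0).
\end{equation}

Let $\Theta(t)=(\sum_k|w_k(t,0)|^6)^{1/6}$. By \eqref{en} with $p=6$, Minkowski's inequality and (A.2), every moment of $\Theta(t)$ is bounded uniformly in $t$. Among any $J$ indices there is one with $|w_i(t,0)|\leq J^{-1/6}\Theta(t)$. Use this on both sides of $k$. The ordering of $u$ and $v$ then gives, for $k>J$,
$$|w_k(t,0)|\leq J^{-1/6}\Theta(t)+u_{k-J}(t,0)-u_{k+J}(t,0).$$
Since $u(t)$ has the law of $\cL\in\cS$, it follows that $\sup_{k\geq K}|w_k(t,0)|\to0$ in probability as $K\to\infty$, uniformly in $t$. The sum $\sum_{k\geq K}|w_k(t,0)|^8$ is at most $\Theta(t)^6$ times the square of this supremum, and at most $\Theta(t)^8$. Therefore
\begin{equation}\label{tail}
\lim_{K\to\infty}\sup_t\sum_{k\geq K}E|w_k(t,0)|^8=0.
\end{equation}

{\bf Step 2}. Choose $t_n\to\infty$ along which the integrand in \eqref{diss} tends to $0$. On bounded intervals, the oscillation of $|w_k(t_n,\cdot)|$ then tends to $0$ in probability. By continuity, so does that of $w_k(t_n,\cdot)$. Passing to a subsequence, $(u(t_n),v(t_n))$ converges in law to $(\cL,\cL+c)$, where the $c_k$ are random constants. By Fatou's lemma $\sum_k|c_k|^6<\infty$, so $\cL+c\in\cS$.

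Realize this convergence almost surely, and start \eqref{spde} from all these initial values with one new noise. Call the solutions $(u^n,v^n)$ and $(\bar u,\bar v)$. By (A.2), \eqref{tail} and the moment bounds, the quantity
$$\sum_kE\big[|u^n_k-\bar u_k|^8+|v_k^n-\bar v_k|^8\big](t,x)$$
is bounded in $(n,x)$ at $t=0$, and tends to $0$ there for each $x$. By \eqref{en} it tends to $0$ for every $(t,x)$. Consequently, for all $t\geq0$ and $x\in\R$,
\begin{equation}\label{const}
\sum_kE|\bar v_k-\bar u_k|^8(t,x)=\lim_ne(t_n+t)=e(\infty).
\end{equation}
Thus the gradient term in \eqref{en} vanishes for the pair $(\bar u,\bar v)$. So $\bar v_k-\bar u_k=c_k(t)$ does not depend on $x$, and $c_k(\cdot)$ is continuous with $c_k(0)=c_k$.

{\bf Step 3}. Let $\bar\eta$ and $\bar\zeta$ be the measures of $\bar u$ and $\bar v$. If $c_k<c_{k+1}$, then for small $t$ and all $x$,
$$\bar u_k-\bar u_{k+1}\geq c_{k+1}(t)-c_k(t)>0.$$
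So $\bar\eta_k$ vanishes on some strip $(0,\tau)\times\R$.

If $c_k>c_{k+1}$, then in the same way $\bar\zeta_k$ vanishes on such a strip. There $\bar\eta_k=-\partial_t(c_1+\dots+c_k)$ is invariant under translations in $x$. It also vanishes near $(0,0)$, because $\cL_k(0)>\cL_{k+1}(0)$. Hence $\bar\eta_k$ again vanishes on a strip.

By Lemma \ref{contact}, both cases have probability zero. All the $c_k$ are therefore equal, and since $c_k\to0$ they are zero. By \eqref{const}, $e(\infty)=0$. The remaining assertions follow because $u(t)$ has law $\cL$, while $v(t)$ is a function of the noise alone and is thus independent of $u(0)$. $\square$

\end{document}
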